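\documentclass[10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,latexsym}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bS}{\mathbf S}

\newtheorem{dummy}{Dummy}
\numberwithin{dummy}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{prop}[dummy]{Proposition}
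\newtheorem{cor}[dummy]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[dummy]{Remark}

\begin{document}

\title{Thin pro-$p$ groups and classical loop algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A pro-$p$ group is thin if it has width two and obliquity zero.
We prove that for every odd prime $p$ there are $2^{\aleph_0}$ pairwise non-commensurable thin pro-$p$ groups.
They are hereditarily just infinite and not linear, and they share one graded Lie algebra,
which is a loop algebra of $\mathfrak{sl}_2$.
A family of the same size exists for every loop algebra, with period prime to $p$,
of a simple Lie algebra belonging to an adjoint simple algebraic group.
For $p>5$ we also prove a structure theorem for all pro-$p$ groups whose graded Lie algebra
has finite codimension in such a loop algebra.
Each of them is either $p$-adic analytic or, in an essentially unique way,
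a group of semilinear automorphisms of a simple Lie algebra over $\F_p((t))$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

One outcome of the coclass theorems~\cite{L-G,Sha:coclass} is that, for a given prime $p$,
there are only finitely many infinite pro-$p$ groups of each coclass, and all of them are $p$-adic analytic.
Klaas, Leedham-Green and Plesken~\cite{KL-GP} proposed to carry the classification further
by means of {\em width} and {\em obliquity}.
A pro-$p$ group $G$ has finite width if its lower central factors $\gamma_i(G)/\gamma_{i+1}(G)$ have bounded order.
Such a group has finite obliquity if, for some constant $c$, every open normal subgroup
lies between $\gamma_{i+c}(G)$ and $\gamma_i(G)$ for some $i$.
The first case to be understood is that of {\em thin} groups, where the factors are elementary abelian
of order at most $p^2$, and $c=1$.
As is customary, groups of maximal class are not counted as thin.

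The standard approach to these groups has two steps, see~\cite{ShZe,Sha:Lie}.
One classifies the possible graded Lie algebras $\bigoplus_i\gamma_i(G)/\gamma_{i+1}(G)$,
and then one determines the groups which belong to each of them.
For thin groups the first step has grown into a theory of thin Lie algebras.
Their two-dimensional homogeneous components are called {\em diamonds}, and in odd characteristic
the degree of the second diamond is one of $3$, $5$, $q$, $2q-1$, with $q$ a power of $p$~\cite{CMNS,AviJur}.
The last case is the subject of Avitabile and Mattarei's paper~\cite{AviMat}, which was our starting point.
The algebras with second diamond in degree $q>5$ have been classified, for $p>3$, in~\cite{ACM}.
The values $3$ and $5$ lead, under assumptions which we recall in Section~\ref{sec:preliminaries},
to just three Lie algebras, and those are {\em loop algebras} of classical simple Lie algebras of type $A_1$ or $A_2$.

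Much less is known about the second step.
Thin $p$-adic analytic groups belonging to the three classical algebras were constructed in~\cite{Mat:thin-groups},
and there are similar linear groups over $\F_p((t))$.
The work closest to ours is that of Ershov~\cite{Ershov}, who found a countable family of subgroups of the Nottingham group
which are not linear, although their graded Lie algebras are loop algebras of $\mathfrak{sl}_2$.
As far as we know, the hereditarily just infinite pro-$p$ groups of finite width described so far
fall into countably many commensurability classes.
They are linear groups~\cite{KL-GP}, Nottingham groups, and certain subgroups of the latter~\cite{Fesenko,BK,Ershov}.
(The branch groups of finite width of~\cite{BG} are not hereditarily just infinite,
and the uncountable families of~\cite{CaMa,ACGMNO} consist of Lie algebras rather than groups.)
Thus, two basic questions are whether thin pro-$p$ groups form a countable list,
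and which groups have a classical loop algebra as their Lie algebra.
This paper addresses both.

The answer to the first question is negative.
According to Theorem~\ref{thm:continuum}, every classical loop algebra, in the sense of Section~\ref{sec:preliminaries},
belongs to $2^{\aleph_0}$ pairwise non-commensurable pro-$p$ groups,
all of them hereditarily just infinite and none of them linear.
In particular, there are that many thin pro-$p$ groups for every odd $p$,
and that many hereditarily just infinite pro-$p$ groups of finite width and finite obliquity for every $p$.
Also, non-linear groups occur for root systems of every rank.

Nevertheless, all these groups have a common description.
Let $P$ be the linear pro-$p$ group over $K=\F_p((t))$ which is naturally attached to the loop algebra,
and let $\cN$ be the Nottingham group, acting on $P$ by field automorphisms.
Our main result, Theorem~\ref{thm:main}, concerns a pro-$p$ group $G$, with $p>5$, whose graded Lie algebra with respect to some filtration
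has finite codimension in the loop algebra.
It states that either $G$ is $p$-adic analytic, or $G$ embeds in $P\rtimes\cN$, uniquely up to conjugation
once the identification of Lie algebras is fixed.
In the latter case $G$ is linear if it induces a finite group of automorphisms of $K$.
Otherwise $G$ is not linear, and acts faithfully on $K$.
In short, a classical loop algebra forces a group to be {\em semilinear}.
The consequence for thin groups is Corollary~\ref{cor:thin-structure}.
Thin groups whose Lie algebra is not classical are not considered here.

The examples come from the fact that any action of a finite $p$-group on $K$ is a limit of faithful actions.
We prove this by combining the Galois-theoretic method which Leedham-Green and Weiss, and Camina~\cite{Camina},
used to embed groups in $\cN$, with the congruence on which the field of norms of Fontaine and Wintenberger
is based~\cite{Wintenberger}.
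The structure theorem rests on Theorem~\ref{thm:vanishing}, which says that the cohomology of the loop algebra
with coefficients in a certain algebra of derivations vanishes up to dimension two.
In characteristic zero, deformations of the positive parts of affine Kac--Moody algebras were studied by Fialowski~\cite{Fialowski}.
Our proof is independent of those results, and adapts the reduction to $\SL_2$
in Demazure's proof of Bott's theorem~\cite{Demazure}.

We construct $P\rtimes\cN$ in Section~\ref{sec:preliminaries}, and in Section~\ref{sec:linear}
we decide which of the relevant subgroups are linear.
Section~\ref{sec:examples} contains the examples.
The structure theorem is stated in Section~\ref{sec:structure}, and its proof occupies the last two sections.

\section{General facts on classical loop algebras}\label{sec:preliminaries}

Subgroups of profinite groups are understood to be closed, and homomorphisms to be continuous.
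A profinite group is {\em linear} if it has a faithful finite-dimensional representation over a non-archimedean local field.
Two profinite groups are {\em commensurable} if they have isomorphic open subgroups.
By inducing representations one sees that linearity is preserved by commensurability.
An infinite pro-$p$ group is {\em hereditarily just infinite} if every non-trivial subgroup with open normalizer is open.

A {\em filtration} of a pro-$p$ group $G$ is a chain of open subgroups $G=G_1\supseteq G_2\supseteq\cdots$
with trivial intersection and with $[G_i,G_j]\subseteq G_{i+j}$.
It gives a graded Lie ring $\gr G=\bigoplus_{n\ge1}G_n/G_{n+1}$.
Subgroups are given the induced filtration.
We often use the fact that subgroups $U\subseteq V$ with $\gr U=\gr V$ are equal.
For a graded space $X$ we write $X_{\ge a}=\bigoplus_{n\ge a}X_n$ and $X^+=X_{\ge1}$.

Let $\bS$ be an absolutely simple algebraic group of adjoint type over $\F_p$,
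and assume that its Lie algebra $\fs$ is absolutely simple.
For $p>3$ this assumption only excludes type $A_l$ with $p$ dividing $l+1$.
Put $d=\dim\fs$.
Let $m$ be a positive integer prime to $p$, and fix an action on $\bS$ of the group scheme of $m$-th roots of unity.
It determines a grading $\fs=\bigoplus_{\bar n\in\Z/m\Z}\fs_{\bar n}$, and we set
\[
\cL=\bigoplus_{n\in\Z}\fs_{\bar n}\otimes u^n\subseteq\fs\otimes\F_p[u,u^{-1}].
\]
We call $\cL^+$ a {\em classical loop algebra}.
We put $t=u^m$, $\cO=\F_p[[t]]$ and $K=\F_p((t))$.

Throughout the paper $L$ denotes a graded subalgebra of finite codimension in $\cL^+$.
An {\em $L$-group} is a filtered pro-$p$ group $G$ together with an identification of graded Lie rings $\gr G=L$.
If $L$ is generated by $L_1$, then the filtration of an $L$-group is its lower central series.
This applies to $\cL^+=\fs\otimes t\F_p[t]$, which is the case $m=1$.

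It also applies to the three thin examples.
For $p$ odd, take $\bS=\PGL_2$ and $m=2$, acting through the involution in a split or non-split maximal torus.
Then $\dim\fs_{\bar0}=1$ and $\dim\fs_{\bar1}=2$, and $\cL^+$ has the {\em covering property}:
$[x,\cL_1]=\cL_{n+1}$ for every nonzero $x\in\cL_n$.
For $p>3$, take $\bS=\PGL_3$ and $m=6$, with the outer action which makes $\cL^+$
the positive part of the affine algebra $A_2^{(2)}$ in its principal grading.
This has the covering property as well, with second diamond in degree $5$.
In all three cases every $\cL^+$-group $G$ is thin, because a normal subgroup which contains an element of
$G_n\setminus G_{n+1}$ contains $G_{n+1}$.
Conversely, it is proved in~\cite{CMNS} (see also~\cite{Car:addendum,Mat:thin-groups})
that the graded Lie algebra of an infinite thin pro-$p$ group is one of these three in each of the following cases:
\begin{enumerate}
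\item[(T3)] $p>3$, the second diamond has degree $3$, and there is no diamond in degree $4$;
\item[(T5)] $p>5$, and the second diamond has degree $5$.
\end{enumerate}

The following properties of $L$-groups are of a standard kind.

\begin{lemma}\label{lemma:narrow}
Suppose that $L\supseteq\cL_{\ge a}$, put $c=d(a+m)$, and let $G$ be an $L$-group.
\begin{enumerate}
\item If $0\neq x\in\cL_i$, then the $\cL_{\ge a}$-module generated by $[x,\cL_{\ge a}]$ contains $\cL_{\ge i+c}$.
\item The algebra $L$ is finitely generated, and $[G_a,G_a]\supseteq G_{a+m+c}$.
\item Every non-trivial subgroup of $G$ normalized by $G_a$ lies between $G_{i+c}$ and $G_i$, for some $i$.
\end{enumerate}
In particular, $G$ is finitely generated and hereditarily just infinite, and has no soluble open subgroup.
\end{lemma}

\begin{proof}
Write $x=\bar x\otimes u^i$.
Since $\fs$ is simple, it is spanned by the left-normed brackets $[\bar x,y_1,\ldots,y_k]$
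with $1\le k\le d$ and all $y_j$ homogeneous.
Lift each $y_j$ to an element of $\cL$ whose degree is at least $a$ and less than $a+m$,
and multiply the last of them by an arbitrary non-negative power of $t$.
This proves (1).
Taking $a\le i<a+m$ we find that $[\cL_{\ge a},\cL_{\ge a}]\supseteq\cL_{\ge a+m+c}$, which gives (2).
To prove (3), take $i$ maximal such that $G_i$ contains the subgroup,
and apply (1) to an element of degree $i$ in its graded Lie ring.
\end{proof}

Now we construct the group in which our $L$-groups will lie.
Let $\partial=u\,\frac{d}{du}$, and let
\[
M=\cL\rtimes\F_p[t,t^{-1}]\,\partial,
\]
graded so that $t^j\partial$ has degree $jm$.
We regard $M$ as a Lie algebra of operators on $\fs((u))=\fs\otimes\F_p((u))$, with $\cL$ in its adjoint action.
For every $a$ we have
\begin{equation}\label{eq:no-invariants}
\{z\in M\mid [z,\cL_{\ge a}]=0\}=0.
\end{equation}
In fact, if $z=x+f\partial$ commutes with a nonzero $y\in\cL$ and with $ty$, then $mfty=0$, whence $f=0$.
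Then $x$ centralizes $\fs$, and so $x=0$.

Let $\zeta$ be a primitive $m$-th root of unity and let $\F=\F_p(\zeta)$.
The group $\Gamma=\langle\zeta\rangle\rtimes\Gal(\F/\F_p)$ acts on $\bS(\F((u)))$,
where $\zeta$ acts by the given automorphism of $\bS$ combined with $u\mapsto\zeta^{-1}u$.
Let $P$ be the group of fixed points of $\Gamma$ in the kernel of $\bS(\F[[u]])\to\bS(\F)$.
It is contained in $\bS(\F_p[[u]])$, and so it is linear and acts faithfully on $\fs((u))$.
By Galois descent, $P$ is a compact open subgroup in the group of $K$-points of a form of $\bS$,
whose Lie algebra is the $u$-adic completion $\mathfrak g$ of $\cL$.

The {\em Nottingham group} $\cN$ consists of the automorphisms $\sigma$ of $K$ with $\sigma(t)\in t+t^2\cO$.
As $m$ is prime to $p$, each $\sigma$ extends uniquely to $\F_p((u))$ in such a way that $\sigma(u)\in u(1+t\cO)$.
Thus $\cN$ acts on $\fs((u))$, and it normalizes $P$ because it commutes with $\Gamma$.
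We set
\[
A=P\rtimes\cN,
\]
and write $\rho\colon A\to\cN$ for the projection.
An element $g\in A$ acts on $\mathfrak g$ as a Lie ring automorphism which is semilinear with respect to $\rho(g)$.

Let $\cE_n$ be the space of additive operators on $\fs((u))$ which raise $u$-adic valuations by at least $n$.
The subgroups $A_n=A\cap(1+\cE_n)$ form a filtration of $A$.
By applying an element of $A_n$ to $\fs\otimes1$ one sees that $A_n=P_n\cN_n$,
where $P_n=P\cap A_n$ and $\cN_n=\cN\cap A_n$.

\begin{lemma}\label{lemma:A}
We have $\gr A=M^+$ and $\gr P=\cL^+$.
For $1\le k\le n$ the group $A_n/A_{n+k}$ is elementary abelian.
It has a structure of $\cO$-module, generated by $d+1$ elements,
for which conjugation by any $g\in A$ is semilinear with respect to $\rho(g)$.
\end{lemma}

\begin{proof}
The map $g\mapsto g-1$ induces an injective homomorphism $A_n/A_{n+k}\to\cE_n/\cE_{n+k}$,
which commutes with conjugation by $A$.
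We claim that its image is that of $M_{\ge n}$.

The factors of the congruence filtration of $\bS(\F[[u]])$, after the first, are the $\Gamma$-modules $\fs\otimes\F u^j$.
Their first cohomology vanishes, because $m$ is prime to $p$ and by the additive form of Hilbert's Theorem~90.
Hence fixed points of $\Gamma$ lift along the filtration, and the image of $P_n$ is that of $\cL_{\ge n}$.
The elements of $\cN_n$ are given by $\sigma(u)=u(1+f)$, for arbitrary $f\in\cO\cap u^n\F_p[[u]]$,
and they satisfy $\sigma-1\equiv f\partial$ modulo $\cE_{2n}$.
This proves the claim.

The case $k=1$ gives the first assertion, as group commutators correspond to commutators of operators.
The module structure is left multiplication of operators by elements of $\cO$.
The module is generated by the image of $M_n\oplus\cdots\oplus M_{n+m-1}$, a space of dimension $d+1$.
\end{proof}

We call a subgroup $G$ of $A$ an {\em $L$-subgroup} if the subalgebra $\gr G$ of $M^+$ equals $L$.
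For example, $P$ is an $\cL^+$-subgroup.

\section{Linear and non-linear $L$-subgroups}\label{sec:linear}

Linearity of an $L$-subgroup can be read off from its action on the field $K$.
The reason is that a field automorphism of infinite order forces centralizers to be small.

\begin{lemma}\label{lemma:centralizer}
If $g\in A$ and $\rho(g)$ has infinite order, then
\[
\lim_{n\to\infty}\frac1n\log_p|C_{A/A_n}(g)|=0.
\]
\end{lemma}

\begin{proof}
Put $\sigma=\rho(g)$ and fix a positive integer $N$.
The elements $\sigma^j(t)$ are distinct, and so the Vandermonde determinant
$\Delta=\det\bigl(\sigma^j(t)^i\bigr)_{0\le i,j<N}$ is a nonzero element of $\cO$, say of $t$-adic valuation $v$.
Fix an integer $k>Nv$.
For $n\ge k$ consider the $\cO$-module $X=A_n/A_{n+k}$, the subspace $C$ of fixed points of $g$ in it,
and the $\F_p$-linear map
\[
C^N\to X,\qquad (c_0,\ldots,c_{N-1})\mapsto\sum_i t^ic_i.
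\]
If $\sum_it^ic_i=0$, then applying $g^j$ gives $\sum_i\sigma^j(t)^ic_i=0$ for all $j$, whence $\Delta c_i=0$ for all $i$.
The kernel of $\Delta$ on $X$ has the same dimension as $X/\Delta X$, which is at most $(d+1)v$.
Therefore,
\[
N\dim C\le\dim X+N(d+1)v\le2(d+1)k.
\]
The order of the centralizer of $g$ in $A/A_n$ is at most the product of the numbers of its fixed points
on the factors of the series induced by $A\supseteq A_k\supseteq A_{2k}\supseteq\cdots$.
The first and last factors have order bounded independently of $n$.
Hence the upper limit of the sequence in the statement is at most $2(d+1)/N$, and $N$ was arbitrary.
\end{proof}

We need the following theorem of Pink~\cite[Corollary~0.5]{Pink}.
A compact linear group $G$ over a local field has normal subgroups $H_3\subseteq H_2\subseteq H_1$ such that
$G/H_1$ is finite, $H_1/H_2$ is abelian, $H_3$ is soluble,
and $H_2/H_3$ is isomorphic to the image in the adjoint group of a compact open subgroup of $\mathbf H(E)$,
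for some simply connected semisimple group $\mathbf H$ over a local field $E$.

\begin{prop}\label{prop:dichotomy}
Let $G$ be an $L$-subgroup of $A$.
Then either $\rho(G)$ is finite, and $G$ is linear and commensurable with $P$,
or $\rho$ is injective on $G$, and $G$ is not linear.
\end{prop}

\begin{proof}
By Lemma~\ref{lemma:narrow} the normal subgroup $G\cap P$ is open in $G$ or trivial.
If it is open, then for large $n$ we have $G_n\subseteq P_n$ and $\gr G_n=\gr P_n$.
Hence $G_n=P_n$, and the first alternative holds.

Suppose that $G\cap P=1$ and, for a contradiction, that $G$ is linear.
In Pink's theorem, Lemma~\ref{lemma:narrow} forces $H_3$ to be trivial and $H_2$ to be open.
Thus an open subgroup $U$ of $G$ may be identified with a compact open subgroup of $\mathbf H(E)$, with $\mathbf H\neq1$.
Let $\mathbf T$ be a maximal torus of $\mathbf H$ defined over $E$, and put $B=U\cap\mathbf T(E)$.
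This abelian group is an $E$-analytic manifold of positive dimension, and its torsion subgroup is finite.
Choose $g\in B$ of infinite order.
Then $\rho(g)$ has infinite order.

Let $U(j)$ be the congruence subgroups of $U$ with respect to an invariant lattice in a faithful representation of $\mathbf H$.
There is a constant $C>0$ such that
\[
\log_p|U:U(j)|\le Cj\quad\text{and}\quad\log_p|B:B\cap U(j)|\ge j/C
\]
for large $j$.
By Lemma~\ref{lemma:narrow} we have $G_{i+c}\subseteq U(j)\subseteq G_i$,
where $c$ is fixed and $i=i(j)$ tends to infinity with $j$.
Since $\log_p|G:G_i|$ grows linearly with $i$, the first inequality shows that $i/j$ is bounded.
The second shows that the image of $B$ in $A/A_{i+c}$, which centralizes $g$, has order at least $p^{j/C}$.
This contradicts Lemma~\ref{lemma:centralizer}.
\end{proof}

\begin{rem}
Jaikin-Zapirain~\cite{Jaikin} proved that a just infinite pro-$p$ group which is linear over a commutative profinite ring
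is linear over $\Z_p$ or $\F_p[[t]]$.
Hence the groups in the second alternative are not linear over any such ring.
\end{rem}

\section{Uncountably many thin pro-$p$ groups}\label{sec:examples}

In this section we place no restriction on $p$ beyond those in the definition of $\cL$.

\begin{theorem}\label{thm:continuum}
For every classical loop algebra $\cL^+$, the group $A$ has $2^{\aleph_0}$ pairwise non-commensurable $\cL^+$-subgroups
which are not linear.
All of them are hereditarily just infinite.
\end{theorem}

Applying this to the thin loop algebras of $\mathfrak{sl}_2$, and to $\bS=\PGL_3$ with $m=1$ when $p=2$,
and using Lemma~\ref{lemma:narrow}, we obtain the following.

\begin{cor}\label{cor:thin-continuum}
For every odd prime $p$ there are $2^{\aleph_0}$ pairwise non-commensurable thin pro-$p$ groups
which are hereditarily just infinite, are not linear, and have isomorphic graded Lie algebras.
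For $p=2$ the same holds with ``of finite width and finite obliquity'' in place of ``thin''.
\end{cor}

The groups will be limits of linear ones, which induce larger and larger finite groups of automorphisms of $K$.

\begin{lemma}\label{lemma:faithful}
Let $H$ be a finite $p$-group, let $\alpha\colon H\to\cN$ be a homomorphism, and let $n\ge1$.
There is an injective homomorphism $\alpha'\colon H\to\cN$ which induces the same action on $\cO/t^n\cO$ as $\alpha$.
\end{lemma}

\begin{proof}
By working down a chief series of $H$ through the kernel $Z$ of $\alpha$, we may assume that $Z$ has order $p$,
and hence is central.
Let $K_0$ be the fixed field of $\alpha(H)$, so that $\Gal(K/K_0)=H/Z$,
and let $\mathcal G\subseteq\mathcal G_0$ be the absolute Galois groups of $K$ and $K_0$.
Since $K_0$ has characteristic $p$ we have $H^2(\mathcal G_0,\Z/p\Z)=0$, see~\cite[II.2.2]{Serre}.
Therefore, the map $\mathcal G_0\to H/Z$ lifts to a homomorphism $\psi\colon\mathcal G_0\to H$.

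Every product $\psi\chi$ with $\chi\in\Hom(\mathcal G_0,Z)$ is another lift.
The group $\Hom(\mathcal G_0,Z)$ is infinite by Artin--Schreier theory, and only finitely many of its elements vanish on $\mathcal G$.
Thus the lifts restrict to infinitely many homomorphisms $\mathcal G\to Z$.
They give infinitely many extensions $K'$ of $K$ of degree $p$, each carrying a faithful action of $H$
which extends the given action on $K$.
Again by Artin--Schreier theory, only finitely many cyclic extensions of $K$ of degree $p$ are unramified
or have ramification break below a given bound.
Hence we can choose $K'=\F_p((s))$, totally ramified over $K$, with $z(s)\equiv s\pmod{s^{pn}}$ for all $z\in Z$.

The norm $t'=\prod_{z\in Z}z(s)$ is a uniformizer of $K$, and $t'\equiv s^p\pmod{s^{pn}}$.
For $h\in H$ write $h(s)=f_h(s)$ and $h(t')=g_h(t')$, with $f_h,g_h\in\F_p[[X]]$.
Then
\[
g_h(s^p)\equiv g_h(t')=h(t')\equiv h(s)^p=f_h(s^p)\pmod{s^{pn}},
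\]
and so $f_h\equiv g_h\pmod{X^n}$.
Transport the action of $H$ from $K'$ to $K$ along the isomorphism $s\mapsto t'$.
The resulting action is faithful and agrees with $\alpha$ on $\cO/t^n\cO$.
It takes values in $\cN$ because $H$ is a $p$-group.
\end{proof}

\begin{lemma}\label{lemma:perturb}
Let $G$ be an $\cL^+$-subgroup of $A$ which contains $P_n$.
Then there is an $\cL^+$-subgroup $G'$ with $G'A_n=GA_n$ and $G'\cap P=P_n$.
\end{lemma}

\begin{proof}
Note that $P_n$ is normal in $A$, and that $G_n=P_n$ because both have graded Lie ring $\cL_{\ge n}$.
Apply Lemma~\ref{lemma:faithful} to the action of $G/P_n$ on $K$, with a sufficiently high power of $t$.
We obtain a homomorphism $\rho'\colon G\to\cN$ with kernel $P_n$ which is congruent to $\rho$ modulo $\cN_n$.
Write $g\in G$ as $a(g)\rho(g)$, with $a(g)\in P$.
Because $\cN_n$ acts trivially on $P/P_n$, the rule
\[
g\mapsto a(g)\rho'(g)P_n
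\]
defines a homomorphism of $G$ into $A/P_n=(P/P_n)\rtimes\cN$.
Let $G'/P_n$ be its image.
Since $a(g)\rho'(g)$ is congruent to $g$ modulo $A_n$, we have $G'A_n=GA_n$ and $G'\cap A_n=P_n$.
Hence $\gr G'=\cL^+$.
Finally, $G'\cap P=P_n$ because $\rho'$ has kernel $P_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:continuum}]
The subgroups of $A$ form a compact metrizable space, namely, the inverse limit of the finite sets of subgroups of the groups $A/A_n$.
The $\cL^+$-subgroups form a closed subset.
Let $\cX$ be the set of linear $\cL^+$-subgroups, which contains $P$, and let $\cY$ be its closure.

By Proposition~\ref{prop:dichotomy} and its proof, $\cX$ is the union of the closed sets
$\cY_a=\{G\in\cY\mid G\supseteq P_a\}$.
Any non-empty open subset of $\cY$ contains some $G\in\cX$, and hence, for all large $n$,
the group $G'\in\cX$ given by Lemma~\ref{lemma:perturb}.
For large $n$ this group does not contain $P_a$.
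Thus each $\cY_a$ is nowhere dense.
By Baire's theorem, both $\cX$ and $\cY\setminus\cX$ are dense in $\cY$.
In particular, $\cY$ has no isolated points.

For positive integers $a$ and $b$, let $\mathcal C_{a,b}$ be the set of pairs $(G,G')\in\cY\times\cY$ such that
$G_a$ is isomorphic to some subgroup $U$ with $G'_b\subseteq U\subseteq G'$.
The commensurability relation on $\cY$ is the union of these sets.
We claim that each of them is closed.

By Lemma~\ref{lemma:narrow}(2), for every $j$ there is an $n\ge\max(a,b)$, independent of $G$, $G'$ and $U$,
such that the $j$-th derived subgroups satisfy $G_a^{(j)}\supseteq G_n$ and $U^{(j)}\supseteq G'_n$.
So the finite groups $G_a/G_a^{(j)}$ and $U/U^{(j)}$ are determined by the images of $G$ and $U$ in $A/A_n$.
If $(G,G')$ lies in the closure of $\mathcal C_{a,b}$, it follows that for each $j$ there is a $U$ between $G'_b$ and $G'$ with
$G_a/G_a^{(j)}\cong U/U^{(j)}$.
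There are finitely many choices for $U$, and so one of them works for all $j$.
An inverse limit of non-empty finite sets of isomorphisms is non-empty, whence $G_a\cong U$, and the claim is proved.

The set $\mathcal C_{a,b}$ does not meet the dense set $\cX\times(\cY\setminus\cX)$, and so it is nowhere dense.
Thus commensurability is a meagre relation on $\cY$.
By Mycielski's theorem~\cite[Theorem~19.1]{Kechris}, for any meagre binary relation on a non-empty perfect Polish space
there is a Cantor set of pairwise unrelated points.
In our case at most one of those points lies in $\cX$, as all members of $\cX$ are commensurable with $P$.
The remaining ones are the required groups, and they are hereditarily just infinite by Lemma~\ref{lemma:narrow}.
\end{proof}

\begin{rem}
Several of the periodic thin Lie algebras, such as those discussed in~\cite{AviMat}, are determined by a finite-dimensional quotient.
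The proof above shows that the opposite holds for the groups in $\cY$, including $P$.
Each quotient $G/G_n$ is shared by linear and by non-linear $\cL^+$-groups.
\end{rem}

\section{The groups with a given loop algebra}\label{sec:structure}

For the rest of the paper we assume that
\begin{equation}\label{eq:prime}
\text{either $p>5$, or $p=5$ and $\bS$ has type $A_1$.}
\end{equation}
Our main result says that, apart from $p$-adic analytic groups, there are no $L$-groups other than those inside $A$.

\begin{theorem}\label{thm:main}
Assume~\eqref{eq:prime}.
Let $L$ be a graded subalgebra of finite codimension in a classical loop algebra $\cL^+$, and let $G$ be an $L$-group.
Then exactly one of the following holds:
\begin{enumerate}
\item $G$ is $p$-adic analytic;
\item there is an isomorphism of filtered groups, inducing the identity on $L$, from $G$ onto an $L$-subgroup of $A=P\rtimes\cN$.
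\end{enumerate}
In the second case the isomorphism is unique up to conjugation by an element of $A$.
\end{theorem}

Thus a non-analytic $L$-group comes with an action on the field $K$, canonical up to conjugation.
By Proposition~\ref{prop:dichotomy}, the group is linear exactly when this action is not faithful.

\begin{rem}\label{rem:analytic}
The groups in the first case are semilinear too, for a well-known reason.
By Lemma~\ref{lemma:narrow} the $\Q_p$-Lie algebra of such a group is simple, and the adjoint representation embeds $G$
as an open subgroup of its automorphism group.
Those automorphisms are semilinear over the centroid, which is a finite extension of $\Q_p$.
These groups belong to the class studied in~\cite{KL-GP}, and we do not enumerate them here.
\end{rem}

When $L=\cL^+$ the groups in the second case can be written down more concretely.
If $G$ is an $\cL^+$-subgroup, then $\gr A=\gr G\oplus\gr\cN$, and so $A=G\cN$ and $G\cap\cN=1$.
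Hence $G=\{a\sigma_a\mid a\in P\}$ for a continuous map $a\mapsto\sigma_a$ from $P$ to $\cN$, which satisfies
\begin{equation}\label{eq:twist}
\sigma_{a\,\sigma_a(b)}=\sigma_a\sigma_b,\qquad\text{and}\qquad\sigma_a\in\cN_{n+1}\ \text{ whenever }a\in P_n.
\end{equation}
Conversely, any continuous map satisfying~\eqref{eq:twist} gives an $\cL^+$-subgroup.
This is the usual description of a regular subgroup of a holomorph.
The group $G$ is then the space $P$ with the new multiplication $a\circ b=a\,\sigma_a(b)$.
Together with the result of~\cite{CMNS} quoted in Section~\ref{sec:preliminaries}, we obtain the following.

\begin{cor}\label{cor:thin-structure}
The infinite thin pro-$p$ groups which satisfy {\rm(T3)} or {\rm(T5)} and are not $p$-adic analytic
are precisely the groups $(P,\circ)$, where $P$ belongs to the corresponding thin loop algebra and $\circ$ is given by
a continuous solution of~\eqref{eq:twist}.
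Such a group is linear if the set of all $\sigma_a$ is finite.
Otherwise the $\sigma_a$ are pairwise distinct and the group is not linear.
Each of the three algebras gives $2^{\aleph_0}$ commensurability classes.
\end{cor}

We will deduce Theorem~\ref{thm:main} from a result on Lie algebras.
We write $H^q(L,M)$ for the Lie algebra cohomology computed with finite sums of homogeneous cochains.

\begin{theorem}\label{thm:vanishing}
Assume~\eqref{eq:prime}.
For every graded subalgebra $L$ of finite codimension in $\cL^+$ we have
\[
H^0(L,M)=H^1(L,M)=H^2(L,M)=0.
\]
\end{theorem}

The derivations $t^j\partial$ cannot be left out of the coefficients, since they give nonzero classes in $H^1(L,\cL)$.
They are the infinitesimal counterpart of the field automorphisms in Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

In this section we assume Theorem~\ref{thm:vanishing}, and build a homomorphism $G\to A$ by successive approximation.
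Commutator relations will cause no obstruction.
Power relations may cause one, but only if $G$ is analytic.

Choose homogeneous generators $\xi_1,\ldots,\xi_e$ of $L$, of degrees $d_1,\ldots,d_e$.
Let $F$ be the free pro-$p$ group on $x_1,\ldots,x_e$, where $x_i$ is given weight $d_i$,
and let $F_n$ be the subgroup generated by the commutators in the $x_i$ of total weight at least $n$.
This is the fastest descending series with $[F_i,F_j]\subseteq F_{i+j}$ and $x_i\in F_{d_i}$.
The Lie ring $\cF=\bigoplus_nF_n/F_{n+1}$ is the free Lie $\Z_p$-algebra on the classes of the $x_i$, see~\cite{Lazard}.

Define $\pi\colon F\to G$ by sending $x_i$ to an element of $G_{d_i}$ with class $\xi_i$.
The induced map $\bar\pi\colon\cF\to L$ is surjective, and hence $\pi(F_n)=G_n$ for all $n$.
Let $R$ be the kernel of $\pi$ and put $R_n=R\cap F_n$.
It follows that $\cR=\bigoplus_nR_n/R_{n+1}$ is the kernel of $\bar\pi$.
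Note that $p\cF\subseteq\cR$.
We view $M$ as an $\cF$-module through $\bar\pi$.

Call a homomorphism $\varphi\colon F\to A$ an {\em approximation} if $\varphi(x_i)$ lies in $A_{d_i}$ and has class $\xi_i$, for all $i$.
Then $\varphi(F_n)\subseteq A_n$, and $\varphi$ induces $\bar\pi$ on the graded Lie rings.
We say that $\varphi$ has {\em precision} $k$ if $\varphi(R_n)\subseteq A_{n+k}$ for all $n$.
Approximations exist by Lemma~\ref{lemma:A}, and all of them have precision $1$.

\begin{lemma}\label{lemma:compare}
Let $\varphi$ and $\varphi'$ be approximations with $\varphi'(x_i)\in\varphi(x_i)A_{d_i+k}$ for all $i$, where $k\ge1$.
Then $\varphi(w)^{-1}\varphi'(w)\in A_{n+k}$ for all $w\in F_n$, and the classes of these elements in $M_{n+k}$
define a derivation $\cF\to M$ of degree $k$.
\end{lemma}

\begin{proof}
For $a\in A_i$, $a'\in A_j$, $b\in A_{i+k}$ and $b'\in A_{j+k}$ the standard commutator identities give
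\begin{equation}\label{eq:Leibniz}
[ab,a'b']\equiv[a,a'][a,b'][b,a']\pmod{A_{i+j+k+1}}.
\end{equation}
Hence the subgroups $B_n=\{(a,ab)\mid a\in A_n,\ b\in A_{n+k}\}$ of $A\times A$ satisfy $[B_i,B_j]\subseteq B_{i+j}$,
and so $(\varphi,\varphi')$ maps $F_n$ into $B_n$.
The map which sends $(a,ab)$ to the class of $b$ is a homomorphism $B_n/B_{n+1}\to M_{n+k}$,
and~\eqref{eq:Leibniz} is the Leibniz rule.
\end{proof}

Let $\varphi$ have precision $k$.
Sending $r\in R_n$ to the class of $\varphi(r)$ in $M_{n+k}$ defines a homomorphism of $\cF$-modules
$\eta\colon\cR\to M$, of degree $k$.
Since $pM=0$, the formula
\[
\kappa(\bar\pi(f))=\eta(pf),\qquad f\in\cF,
\]
gives a well-defined homomorphism of $L$-modules $\kappa\colon L\to M$, also of degree $k$.

\begin{lemma}\label{lemma:improve}
If $\kappa=0$, then there is an approximation $\varphi'$ of precision $k+1$ with
$\varphi'(x_i)\in\varphi(x_i)A_{d_i+k}$ for all $i$.
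\end{lemma}

\begin{proof}
By hypothesis $\eta$ factors through $\cR/p\cF$, which is the kernel of the homomorphism of Lie $\F_p$-algebras
$\cF/p\cF\to L$.
By the five-term exact sequence, the obstruction to extending $\eta$ to a derivation $D\colon\cF/p\cF\to M$
of degree $k$ lies in $H^2(L,M)$.
Hence such a $D$ exists.
Choose $b_i\in A_{d_i+k}$ whose class is the value of $-D$ on the class of $x_i$, and put $\varphi'(x_i)=\varphi(x_i)b_i$.
The derivation of Lemma~\ref{lemma:compare} is then $-D$.
So for $r\in R_n$ with class $\bar r$, the class of $\varphi'(r)$ in $M_{n+k}$ is $\eta(\bar r)-D(\bar r)=0$.
\end{proof}

\begin{lemma}\label{lemma:analytic}
If $\kappa\neq0$, then $G$ is $p$-adic analytic.
\end{lemma}

\begin{proof}
First, $\kappa$ is injective.
Otherwise its kernel would have finite codimension by Lemma~\ref{lemma:narrow}(1).
The top component of its image would then be centralized by $L$, contrary to~\eqref{eq:no-invariants}.

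Let $n>k$, and let $g\in G_n$ have class $\bar g\neq0$ in $L_n$.
We claim that $g^p$ lies in $G_{n+k}$ and has class $-\kappa(\bar g)$.
Let $j$ be the largest integer with $j\le n+k+1$ and $g^p\in G_j$.
Then $j>n$.
Choose $w\in F_n$ and $v\in F_j$ with $\pi(w)=g$ and $\pi(v)=g^p$.
The element $r=w^pv^{-1}$ lies in $R_n$, and its class is $p$ times that of $w$.
Thus $\varphi(r)$ has class $\kappa(\bar g)\neq0$ in $M_{n+k}$.
Now $\varphi(w)^p\in A_{2n}\subseteq A_{n+k+1}$ by Lemma~\ref{lemma:A}.
Hence $\varphi(v)$ lies in $A_{n+k}\setminus A_{n+k+1}$, with class $-\kappa(\bar g)$.
This shows that $j\le n+k$, and so the class of $g^p$ in $L_j$ is not zero.
That is also the class of $\varphi(v)$ in $M_j$.
Therefore $j=n+k$, and the claim follows.

Thus the $p$-th power map induces injective linear maps $L_n\to L_{n+k}$ for $n>k$.
The components of $L$ have bounded dimension, and so these maps are bijective for all large $n$.
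For such $n$ we conclude that
\[
G_n^p\supseteq G_{n+k}\supseteq[G_n,G_n].
\]
Hence the open subgroup $G_n$ is powerful.
As it is finitely generated, $G$ is $p$-adic analytic by~\cite[Theorem~8.1]{DDMS}.
\end{proof}

We can now complete the proof of Theorem~\ref{thm:main}.
Suppose that $G$ is not $p$-adic analytic.
Lemmas~\ref{lemma:improve} and~\ref{lemma:analytic} yield approximations $\varphi_k$ of precision $k$, for all $k\ge1$,
with $\varphi_{k+1}\equiv\varphi_k$ modulo $A_{k+1}$.
Their limit is an approximation which vanishes on $R$.
It induces a homomorphism $G\to A$ which maps $G_n=\pi(F_n)$ into $A_n$, and induces the inclusion of $L$ in $M^+$.
This is an isomorphism of filtered groups onto an $L$-subgroup, and so (2) holds.

If (2) holds, then by Lemma~\ref{lemma:A} the sections $G_n/G_{2n}$ are elementary abelian of unbounded rank.
Hence $G$ has infinite rank, and (1) fails.

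Finally, let $\iota$ and $\iota'$ be two isomorphisms as in (2).
The approximations $\iota\pi$ and $\iota'\pi$ satisfy the hypothesis of Lemma~\ref{lemma:compare} with $k=1$.
Suppose that they satisfy it for some $k$.
The resulting derivation vanishes on $\cR$, and so it is a derivation $L\to M$ of degree $k$.
Because $H^1(L,M)=0$, it has the form $x\mapsto[x,z]$ with $z\in M_k$.
After conjugating $\iota$ by an element of $A_k$ with class $z$, the hypothesis holds for $k+1$.
The product of the successive conjugating elements converges, and it conjugates $\iota$ to $\iota'$.
\qed

\section{Proof of Theorem~\ref{thm:vanishing}}\label{sec:proof-vanishing}

We first reduce to the case where $L$ is the sum $\fn$ of the positive root spaces for an affine root system.
Lemma~\ref{lemma:weights} then shows that only multiples of the null root need to be considered as weights of the cohomology.
Those are dealt with in Lemma~\ref{lemma:null}, by means of the Serre relations.

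We extend scalars to an algebraic closure $\bar\F$ of $\F_p$ without changing notation.
This is harmless: if a cocycle defined over $\F_p$ is the coboundary of a cochain over $\bar\F$,
we may apply an $\F_p$-linear retraction $\bar\F\to\F_p$ to the values of that cochain.
The proof of~\eqref{eq:no-invariants} remains valid over $\bar\F$.

We recall the standard form of $\cL$, referring to~\cite[Chapters~6--8]{Kac},
and to~\cite[Section~2]{RLYG} for automorphisms of order prime to $p$ in characteristic $p$.
The automorphism of $\bS$ given by $\zeta$ is conjugate to the product of a diagram automorphism $\tau$, of order $r\le3$ dividing $m$,
and the inner automorphism $\lambda(\zeta)$, where $\lambda$ is a cocharacter of a maximal torus $T$ of $\bS^\tau$.
Hence $\cL$ is spanned by the elements
\[
x\otimes u^{jm/r+\langle\alpha,\lambda\rangle},\qquad j\in\Z,
\]
where $x\in\fs$ has $T$-weight $\alpha$ and $\tau x=\zeta^{jm/r}x$.
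Give this element weight $\alpha+j\delta$, and give $t^j\partial$ weight $jr\delta$.
This identifies $\cL$ with the usual loop algebra of the pair $(\fs,\tau)$,
and grades $M$ by the root lattice $Q$ of the corresponding affine root system.
The nonzero weights of $M$ are the roots, and the root multiplicities in $\cL$ are the same as in characteristic zero.
The given $\Z$-grading comes from a homomorphism $Q\to\Z$ which is positive on $\delta$.

Let $\alpha_1,\ldots,\alpha_l$ be the simple roots of $\fs^\tau$.
The remaining simple root is $\alpha_0=\delta-\theta$.
Here $\theta$ is the highest root if $r=1$, twice the highest short root of $\fs^\tau$ in type $A_{2l}^{(2)}$,
and the highest short root of $\fs^\tau$ otherwise.
Let $w_i$ be the simple reflections, and put $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$.
The invariant form on $Q$ is positive semidefinite with radical $\Z\delta$,
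and $\delta$ is a combination of all the $\alpha_i$ with positive coefficients.
Let $e_i,h_i,f_i\in\cL$ be the Chevalley generators.
Let $\fn$ be the sum of the positive root spaces of $\cL$, and let $\fu_i$ be the sum of those other than $\bar\F e_i$.

For each $i$, the action of $e_i,h_i,f_i$ comes from an action of $\SL_2$ by automorphisms of $M$,
which preserves $\cL$ and $\fu_i$.
Its weights lie between $-4$ and $4$.
As $p\ge5$, both $\cL$ and $M$ are direct sums of symmetric powers $V(n)$ of the natural module, with $n\le4$.
Consequently, for $X=\cL$ or $X=M$,
\begin{equation}\label{eq:onto}
(\ad e_i)^kX_\nu=X_{\nu+k\alpha_i}\qquad\text{whenever }\langle\nu,\alpha_i^\vee\rangle+k\ge0.
\end{equation}

\begin{lemma}\label{lemma:commensurable}
Grade $M$ by any homomorphism $Q\to\Z$ which is positive on $\delta$.
For graded subalgebras $J$ of finite codimension in the positive part of $\cL$,
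the least $q$ with $H^q(J,M)\neq0$ (possibly $q=\infty$) does not depend on $J$.
If $q$ is finite and $J=I\oplus\bar\F x$, with $I$ a graded ideal and $x$ homogeneous,
then restriction identifies $H^q(J,M)$ with the kernel of $x$ on $H^q(I,M)$.
\end{lemma}

\begin{proof}
Each $J$ is joined to $\cL_{\ge a}$, for any large $a$, by a chain of graded ideals with factors of dimension one.
So it is enough to consider $J=I\oplus\bar\F x$.
For every $j$ there is an exact sequence
\[
0\to H^{j-1}(I,M)/xH^{j-1}(I,M)\to H^j(J,M)\to\ker\bigl(x\mid H^j(I,M)\bigr)\to0.
\]
The algebra of operators $\cL$ is closed under $p$-th powers.
As $x$ has positive degree, $x^{p^s}\in I$ for large $s$.
The $p^s$-th power of the action of $x$ on cochains is the action of $x^{p^s}$, which is zero on $H^j(I,M)$.
Thus $x$ acts nilpotently on $H^j(I,M)$, and its kernel there is nonzero unless that space is zero.
Both assertions follow.
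\end{proof}

The weight of a $j$-cochain on a $Q$-graded subalgebra is a sum of at most $j+1$ roots,
and so lies in one of finitely many cosets of $\Z\delta$.
Therefore, for such a subalgebra the complex of finite sums of homogeneous cochains is the same for the $Q$-grading
and for all the $\Z$-gradings of Lemma~\ref{lemma:commensurable}.
We apply that lemma to $L$ and $\fn\cap\cL^+$ with the given grading,
and then to $\fn\cap\cL^+$ and $\fn$ with the grading by height.
This reduces Theorem~\ref{thm:vanishing} to the assertion that $H^q(\fn,M)=0$ for $q\le2$.

\begin{lemma}\label{lemma:weights}
Suppose that the least $q$ with $H^q(\fn,M)\neq0$ is at most $2$.
Then all weights of $H^q(\fn,M)$ lie in $\Z\delta$.
\end{lemma}

\begin{proof}
Each weight $\mu$ of $H^q(\fn,M)$ is a sum of at most three roots, and so $(\mu,\mu)$ takes finitely many values.
Let $\Omega$ be the set of weights for which it is largest.
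We claim that
\begin{equation}\label{eq:reflect}
\text{if $\mu\in\Omega$ and $b=\langle\mu,\alpha_i^\vee\rangle<0$, then $w_i\mu\in\Omega$ and $p$ divides $b$.}
\end{equation}

Put $V=H^q(\fu_i,M)$.
By Lemma~\ref{lemma:commensurable}, $H^q(\fn,M)$ is the kernel of $e_i$ on $V$.
The group $\SL_2$ and the elements $e_i,h_i,f_i$ act on $V$.
Hence the weights of $V$ in $\mu+\Z\alpha_i$ form a $w_i$-invariant set, which is finite.
The highest of them, say $\mu'$, is a weight of the kernel of $e_i$, and so $(\mu',\mu')\le(\mu,\mu)$.
On the line $\mu+\Z\alpha_i$ the quantity $(\nu,\nu)$ is a strictly increasing function of $|\langle\nu,\alpha_i^\vee\rangle|$.
It follows that $\mu'=w_i\mu$, and that $\mu$ is the lowest weight of $V$ on that line.
Thus a nonzero vector of weight $\mu$ in the kernel of $e_i$ is also annihilated by $f_i$, and therefore by $h_i$.
As $h_i$ multiplies it by $b$, we have proved~\eqref{eq:reflect}.

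Let $\alpha_j$ be a simple root of greatest length.
The reflections $w_i$ with $i\neq j$ generate a finite group.
Choose an orbit of this group which meets $\Omega$, and a weight $\mu$ of greatest height in the intersection.
By~\eqref{eq:reflect} we have $\langle\mu,\alpha_i^\vee\rangle\ge0$ for $i\neq j$.
Every root $\beta$ satisfies $|\langle\beta,\alpha_j^\vee\rangle|\le2$, and so $\langle\mu,\alpha_j^\vee\rangle\ge-6$.
In type $A_1^{(1)}$ this integer is also even.
By~\eqref{eq:prime} it cannot be a negative multiple of $p$, and so it is non-negative, again by~\eqref{eq:reflect}.
Thus $(\mu,\alpha_i)\ge0$ for all $i$.
Since $(\mu,\delta)=0$, all these numbers vanish, and $(\mu,\mu)=0$.
The definition of $\Omega$ now gives the conclusion.
\end{proof}

For $i\neq j$ let $s_{ij}$ be the Lie word $(\ad e_i)^{1-a_{ij}}e_j$, which has weight
\[
\beta_{ij}=\alpha_j+(1-a_{ij})\alpha_i=w_i(\alpha_j-\alpha_i).
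\]
Let $\tilde\fn$ be the Lie algebra with generators $e_0,\ldots,e_l$ and relations $s_{ij}=0$.
In characteristic $p$ it need not coincide with $\fn$, but the following weaker statement will suffice.

\begin{lemma}\label{lemma:Serre}
The natural map $\tilde\fn\to\fn$ is surjective, and its kernel is central.
\end{lemma}

\begin{proof}
Let $\nu\notin\Z\delta$ be a non-negative combination of simple roots.
Since $(\nu,\nu)>0$, there is an $i$ with $\langle\nu,\alpha_i^\vee\rangle>0$.
If $\nu$ is a root and is not simple, then $\fn_\nu=[e_i,\fn_{\nu-\alpha_i}]$ by~\eqref{eq:onto}.
For $n>0$ the space $\fn_{n\delta}$ is spanned by the spaces $[e_i,\fn_{n\delta-\alpha_i}]$ with $i\ge1$,
because the simple coroots of $\fs$ span its Cartan subalgebra.
Surjectivity follows by induction on the height.

Now fix $i$, and work for the moment over the localization $\Z_{(p)}$.
By Lazard's elimination theorem, the Lie algebra on $e_0,\ldots,e_l$ subject only to the relations $s_{ij}=0$, for $j\neq i$,
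is the semidirect product of $\Z_{(p)}e_i$ with the free Lie algebra $\mathfrak f$
on the elements $(\ad e_i)^ke_j$, where $j\neq i$ and $0\le k\le-a_{ij}$.
As $-a_{ij}<p$, we may identify the span of these generators with $\bigoplus_{j\neq i}V(-a_{ij})$,
where $e_j$ is a lowest weight vector and the raising operator $e$ is $\ad e_i$.
Thus $\SL_2(\Z_{(p)})$ acts on $\mathfrak f$.

The remaining words $s_{jk}$, with $j\neq i$, lie in $\mathfrak f$ and are annihilated by the lowering operator $f$.
This is clear if $k\neq i$.
If $k=i$, then either $a_{ji}=0$ and the word is already zero, or $a_{ji}<0$ and
the assertion holds because $f[e_i,e_j]$ is a multiple of $e_j$.
The weight of $s_{jk}$ for $\SL_2$ is
\[
-n=(1-a_{jk})a_{ij}+a_{ik}.
\]
Inspection of the affine Cartan matrices shows that $n\le6$, and that $n=4$ in type $A_1^{(1)}$.
So $n<p$ by~\eqref{eq:prime}.
Since $\mathfrak f$ is torsion-free, either $s_{jk}=0$, or $n\ge0$, $e^{n+1}s_{jk}=0$,
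and the elements $e^cs_{jk}/c!$ with $0\le c\le n$ span a submodule for $\SL_2(\Z_{(p)})$.
All those factorials are units.
Hence the ideal generated by the words $s_{jk}$ is invariant under that group.

After base change to $\bar\F$, the Weyl element of $\SL_2$ shows that
$\dim\tilde\fn_\nu=\dim\tilde\fn_{w_i\nu}$ for all $\nu\neq\pm\alpha_i$.
The same equality holds for $\fn$.
For $\nu$ and $i$ as in the first paragraph, $w_i\nu$ has smaller height than $\nu$.
By induction we conclude that $\dim\tilde\fn_\nu=\dim\fn_\nu$ for all $\nu\notin\Z\delta$.
Thus the kernel is an ideal with all its weights in $\Z\delta$, and so it commutes with every $e_i$.
\end{proof}

\begin{lemma}\label{lemma:null}
For $q\le2$ and $n\in\Z$, the component of $H^q(\fn,M)$ of weight $n\delta$ is zero.
\end{lemma}

\begin{proof}
When $a_{ij}=0$ we have $s_{ij}=-s_{ji}$, and we keep only one of these two words.
Consider the sequence
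\begin{equation}\label{eq:complex}
0\to M_{n\delta}\xrightarrow{\ d_0\ }\bigoplus_iM_{\alpha_i+n\delta}
\xrightarrow{\ d_1\ }\bigoplus_{s_{ij}}M_{\beta_{ij}+n\delta}\to0.
\end{equation}
Here $d_0(z)=([e_i,z])_i$.
The map $d_1$ sends $(z_i)_i$ to the values on the words $s_{ij}$ of the derivation $e_i\mapsto z_i$ from the free Lie algebra to $M$.
Clearly $d_1d_0=0$.
We claim that~\eqref{eq:complex} is exact.
The map $d_0$ is injective by~\eqref{eq:no-invariants}, because the $e_i$ generate $\fn$.

The space $M_{\beta_{ij}+n\delta}$ has the same dimension as $M_{\alpha_j-\alpha_i+n\delta}$.
This is zero if $i,j\ge1$, since $\alpha_j-\alpha_i$ is not a weight of $\fs$.
For the words $s_{0j}$ and $s_{j0}$ it can be nonzero only if $\theta+\alpha_j$ is a weight of $\fs$.
That never happens when $r=1$ or in type $A_{2l}^{(2)}$, where $\theta$ is the highest weight of $\fs$.
In the remaining cases $\fs^\tau$ has type $B_l$, $C_l$, $F_4$ or $G_2$.
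Then there is exactly one $j$ for which $\theta+\alpha_j$ is a root, and that root is long.
Long roots occur only together with multiples of $r\delta$.
Hence $s_{0j}$ contributes a one-dimensional space when $n\equiv1\pmod r$, and $s_{j0}$ does so when $n\equiv-1\pmod r$,
and there are no other contributions.
If $r=2$, then $a_{0j}=0$ and the two words count as one.
The dimensions of the three terms of~\eqref{eq:complex} are therefore as follows,
where $l_s$ is the number of short roots among $\alpha_1,\ldots,\alpha_l$:
\[
\begin{array}{l|ccc}
 &\text{first}&\text{second}&\text{third}\\ \hline
r\mid n & l+1 & l+1 & 0\\
r\nmid n,\ \text{type }A_{2l}^{(2)} & l & l & 0\\
r\nmid n,\ \text{other types} & l_s & l_s+1 & 1
\end{array}
\]
In the last case let $s_{ij}$ be the word which contributes.
The restriction of $d_1$ to $M_{\alpha_j+n\delta}$ is $(\ad e_i)^{1-a_{ij}}$, which is surjective by~\eqref{eq:onto}.
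Thus $d_1$ is always surjective, and exactness follows from the dimensions.

The case $q=0$ of the lemma is the injectivity of $d_0$.
A derivation $\fn\to M$ of weight $n\delta$ is determined by its values on the $e_i$, which form an element of the kernel of $d_1$.
Hence it is inner, and this settles the case $q=1$.

Finally, let $\mathfrak e=\fn\oplus M$ be the extension of $\fn$ by the module $M$ defined by a $2$-cocycle of weight $n\delta$.
The value of $s_{ij}$ on the elements $(e_k,0)$ of $\mathfrak e$ lies in $M_{\beta_{ij}+n\delta}$.
Replacing $(e_k,0)$ with $(e_k,z_k)$, where $z_k\in M_{\alpha_k+n\delta}$, adds $d_1((z_k)_k)$ to the family of these values.
As $d_1$ is surjective we can make all of them zero, and we obtain a homomorphism $\tilde\fn\to\mathfrak e$ over $\fn$.
By Lemma~\ref{lemma:Serre} it maps the kernel of $\tilde\fn\to\fn$ to elements of $M$ which are centralized by $\fn$,
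that is, to zero.
So it factors through a splitting $\fn\to\mathfrak e$, whose component in $M$ is a cochain of weight $n\delta$.
Therefore, the cocycle is a coboundary.
\end{proof}

Lemmas~\ref{lemma:weights} and~\ref{lemma:null} together show that $H^q(\fn,M)=0$ for $q\le2$.
This proves Theorem~\ref{thm:vanishing}, and with it Theorem~\ref{thm:main}.

\end{document}
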